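\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\col}{\textsc{Coloring}}
\newcommand{\tsat}{3-\textsc{SAT}}
\newcommand{\rsh}{\textsc{Ref-SH}}
\newcommand{\rcl}{\textsc{Ref-Clique}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\score}{\mathrm{score}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\nocollapse}{$\mathrm{NP}\not\subseteq\mathrm{coNP/poly}$}

\title{Colors and Coin Flips: Graph Coloring Needs $n\log n$ Guessed Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-coloring of an $n$-vertex graph can be found in time $2^nn^{O(1)}$ for
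any $k$, whereas guessing the colors succeeds with probability only $k^{-n}$.
Paturi and Pudl\'ak (STOC 2010) asked whether guessing can catch up: does some
randomized polynomial-time algorithm find a $k$-coloring with probability
$c^{-n}$, for a constant $c$ independent of $k$? We show that, with $k$ part
of the input, the answer is no, unless the unsatisfiability of 3-CNF formulas
with $N$ clauses can be certified by nondeterministic circuits of size
$2^{O(\sqrt N)}$. Under a nondeterministic, non-uniform version of
$\mathrm{FPT}\neq\mathrm{W[1]}$ we exclude every success probability of the
form $n^{-o(n)}$. Blind guessing is then optimal up to a constant factor in
the exponent.

Under either hypothesis, \col\ has witnesses of quasilinear length that cannot
be compressed to linear length, which answers a question of Drucker, Nederlof,
and Santhanam. Under the second one we also exclude success probability
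$2^{-o(n)}$ for CNF formulas with $n^{1+\delta}$ clauses of logarithmic width.
Our main tool is a nondeterministic direct product theorem that tolerates a
loss of logarithmically many bits per instance.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks how many bits a polynomial-time algorithm has to guess in
order to solve a hard problem. The question is easiest to appreciate on an
example.

Suppose that we are handed a graph on $n$ vertices and a number $k$, and must
produce a proper $k$-coloring. With exponential time available, the value of
$k$ hardly matters. Dynamic programming over vertex subsets takes time
$2^{O(n)}$ \cite{Lawler}, and inclusion--exclusion takes time $2^nn^{O(1)}$
\cite{BHK}. Now allow only polynomial time, but accept that the algorithm will
rarely succeed. Picking the colors at random works with probability at least
$k^{-n}$. More careful methods reach $(k!)^{-n/k}$ \cite{FM}, which is still
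$k^{-\Theta(n)}$. For $k=\sqrt n$, all of these guess $\Theta(n\log n)$ bits.
Have we overlooked a way to guess only $O(n)$ bits? Or does dynamic
programming do something that no guess-and-check procedure can imitate?

Paturi and Pudl\'ak \cite{PP} posed this question in 2010, together with its
analogue for \textsc{Hamiltonian Path}; see \cite{Agg} for a recent account.
It is harder to approach than it may seem. The usual way to limit the success
probability of an algorithm is to repeat it and contradict a hypothesis about
running time. But repeating a coloring algorithm $c^n$ times produces nothing
that we do not already have. A negative answer must therefore find some other
use for the algorithm.

We find such a use. We pack $n^{1-o(1)}$ unrelated instances of a hard problem
into one graph, and show that an algorithm that colors this graph with
probability $c^{-n}$ yields unexpectedly short proofs that a \emph{single}
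instance has \emph{no} solution.

\subsection{Background and Motivation}

Following \cite{PP}, we call a randomized polynomial-time algorithm with
one-sided error an \emph{OPP algorithm}, however small its success
probability. As in \cite{Drucker,Agg}, we require it to output a solution
when it succeeds. If this happens with probability at least $2^{-h}$, we call
$h$ its \emph{success exponent}.

\paragraph*{The exponent measures branching.} Random walks, random
restrictions, and search trees with polynomial-time leaves all give OPP
algorithms. More generally, success exponent $h$ is essentially the same thing
as a witness of $h$ bits from which a solution can be decoded in polynomial
time \cite{AM,DNS}. A lower bound on $h$ thus applies to a whole family of
algorithmic techniques at once.

\paragraph*{Time and guessing have come apart.} In October 2026, preprints by
OpenAI and by Anthropic announced that \tsat\ can be solved in time $2^{o(n)}$,
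refuting the Exponential Time Hypothesis; see \cite{Gaspers} for an
exposition. These algorithms count solutions and are not known to improve any
success exponent. Lower bounds on the exponent have consequently been proposed
as a new foundation for fine-grained complexity \cite{Agg}. It is natural to
ask which of these bounds can be \emph{derived} from hypotheses that do not
mention success probabilities.

\paragraph*{The known bounds stop short of linear.} Drucker \cite{Drucker}
proved that, if \nocollapse, then \tsat\ does not have success exponent
$n^{1-\varepsilon}$ for any $\varepsilon>0$. The same follows for \col. The
Linear Witness Hypothesis (LWH) \cite{Agg} postulates an exponent of
$\Omega(n)$ for \tsat, and gives $\Omega(n)$ for \col\ as well. Neither bound
separates guessing from a $2^n$-time algorithm. Drucker, Nederlof, and
Santhanam \cite{DNS} asked whether witnesses of linear length can be ruled out
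for \emph{any} problem whose witnesses have quasilinear length. In \cite{Agg}
such a bound is taken as a further hypothesis, for \textsc{Hamiltonian Path}.

\subsection{Summary of Results}

A \emph{refuter} for a problem is a nondeterministic circuit that accepts
exactly the no-instances of a given size. We use two hypotheses, stated
precisely in Appendix~\ref{sec:hyp}.
\begin{itemize}
\item \rsh\ says that \tsat\ with $N$ clauses has no refuters of size
$2^{O(N^\alpha)}$, for any $\alpha<1$. This is the Satisfiability Hypothesis
\cite{SH,MIT} with refuters in place of algorithms.
\item \rcl\ says that $s$-\textsc{Clique} has no refuters of polynomial size
with a degree that is independent of $s$. This is
$\mathrm{FPT}\ne\mathrm{W[1]}$ with the same replacement.
\end{itemize}
Our results, collected in Table~\ref{tab:results}, are as follows.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
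\begin{tabular}{lll}
\hline
Problem & Success probability & What would follow\\
\hline
\col & $c^{-n}$ & refuters of size $2^{O(\sqrt N)}$ for \tsat\\
\col & $2^{-n(\log n)^{1-\gamma}}$ & refuters of size $2^{O(N^{1/(1+\gamma)})}$ for \tsat\\
\col & $n^{-o(n)}$ & \rcl\ is false\\
\textsc{CNF-SAT} & $2^{-n/(\log n)^{\gamma}}$ & refuters of size $2^{O(N^{1/(1+\gamma)})}$ for \tsat\\
\textsc{CNF-SAT} & $2^{-o(n)}$ & \rcl\ is false\\
\hline
\end{tabular}
\caption{Consequences of OPP algorithms. Here $c>1$ and $0<\gamma\le1$ are
constants, and the CNF formulas have $n^{1+\delta}$ clauses of logarithmic
width.}
\label{tab:results}
\end{table}

\begin{enumerate}
\item Either hypothesis excludes an OPP algorithm for \col\ with success
probability $c^{-n}$ (Theorem~\ref{thm:col}). Under \rsh\ this remains true
if the algorithm only has to handle $k\le2^{(\log n)^{0.51}}$ colors.

\item Under \rcl, no OPP algorithm for \col\ has success exponent $o(n\log
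n)$, even for $k\le n^\delta$ colors. This matches the trivial upper bound.
To our knowledge, these are the first superlinear bounds on the success
exponent of a natural problem solvable in time $2^{O(n)}$ that rest on a
hypothesis not itself about success probabilities.

\item Under \rcl, no OPP algorithm has success exponent $o(n)$ on CNF formulas
with $n$ variables and $n^{1+\delta}$ clauses of width $\delta\log n$
(Theorem~\ref{thm:cnf}).
\end{enumerate}

\paragraph*{Consequences.} The witnesses of \col\ cannot be compressed to
$O(n)$ bits, which gives the example sought in \cite{DNS}. The bounds also
pass to several other graph problems (Section~\ref{sec:app}).

\paragraph*{Scope.} Some assumption is unavoidable, since
$\mathrm{P}=\mathrm{NP}$ would give success probability $1$. Ours are stronger
than \nocollapse. Our results concern a single algorithm that receives $k$ in
its input. They do not exclude a separate algorithm for each fixed $k$, and
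excluding that would prove the LWH (Observation~\ref{obs:lwh}). We do not
address \textsc{Hamiltonian Path}.

\subsection{Overview of Techniques}

The proofs have three ingredients.
\begin{enumerate}
\item \emph{Selection.} Arrange instances of a hard problem in $t$ rows of
length $R$, with a yes-instance somewhere in each row. Pointing at random, we
hit a yes-instance in every row with probability at least $R^{-t}$. We show
that a small circuit which does so with probability $(2/R)^t$, and which knows
when it has succeeded, gives a small refuter. Such a circuit may lose almost
$\log R$ bits per row. Since $R$ can be polynomially large, this is where the
extra factor of $\log n$ comes from.

\item \emph{Packing.} For this gain to be visible, a row must cost far fewer
than $\log n$ vertices, although it holds polynomially many instances. We use
the points of an affine plane as colors and assign one row to each point. The
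vertices belong to the lines. Every vertex is shared by many rows, but any two
vertices of non-parallel lines have exactly one row in common, so the edge
between them can encode a constraint of that row.

\item \emph{Random shifts.} Rows that share vertices may want the same vertex.
We shift each row's values at random. The probability that no collision occurs
is only $2^{-O(n)}$, but an OPP algorithm can afford this.
\end{enumerate}

\subsection{Previous Work}

Paturi and Pudl\'ak \cite{PP} showed that success exponent $(1-\varepsilon)n$
for \textsc{Circuit-SAT} on $n$ inputs gives circuits of subexponential size
for that problem. Their proof feeds the algorithm a circuit that simulates the
algorithm itself, and so it does not apply to CNF formulas or graphs.

The closest work to ours is that of Drucker \cite{Drucker}. From him we take
the plan of turning a solver for many instances into a nondeterministic
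circuit for one instance, by certifying that many coin sequences lead to
success. In his application to \tsat\ the solver loses less than one bit per
instance. A graph on $n$ vertices with success probability $c^{-n}$ puts us
outside that range. Drucker, Nederlof, and Santhanam \cite{DNS} built on his
theorem to exclude witnesses of length polynomial in parameters such as
pathwidth.

Several other steps are classical. Certifying the size of a set by hashing is
due to Goldwasser and Sipser \cite{GS}. Covering a language with polynomially
many tests, each good for a noticeable fraction of it, is the method of Ko
\cite{Ko} for selective sets and of Fortnow and Santhanam \cite{FS} for
instance compression. Packing many instances into one graph so that they share
vertices but not edges goes back to Dell and van Melkebeek \cite{DvM}; see
also \cite{DM}. Those constructions ask for one instance to be solved. In
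ours, every row must be solved at the same time.

\subsection{Discussion and Directions for Further Work}

We leave three questions open.
\begin{enumerate}
\item The constant in our $\Omega(n\log n)$ bound depends on the degree of the
algorithm's running time. Is there one $\varepsilon>0$ for which no OPP
algorithm achieves $n^{-\varepsilon n}$?
\item Can success probability $c^{-n}$ be excluded assuming only \nocollapse?
In our construction each color class must contain a witness for a hard
instance, and the classes have size $O(\log n)$. This is too small for a
polynomial-size instance of an NP-hard problem.
\item Can the bounds be extended to algorithms that accept colorable graphs
without producing a coloring?
\end{enumerate}

\subsection{Paper Organization}

After the definitions in Section~\ref{sec:prelim}, we prove the direct product
theorem in Section~\ref{sec:sel}. We apply it to \col\ in
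Section~\ref{sec:col} and to CNF formulas in Section~\ref{sec:cnf}.
Section~\ref{sec:app} contains the corollaries, and Appendix~\ref{sec:hyp}
lists the hypotheses.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, and $[t]=\{1,\dots,t\}$. Circuits are Boolean with
fan-in two, and their size counts both gates and inputs. A nondeterministic
circuit accepts $x$ if some setting of its auxiliary inputs makes it output
$1$. A \emph{refuter} for $L\subseteq\{0,1\}^\ell$ is a nondeterministic
circuit that accepts exactly the strings outside $L$.

An OPP algorithm runs in polynomial time on all inputs and all coin sequences,
and outputs either a valid solution or $\bot$. It has \emph{success exponent}
$h(n)$ if, for all large $n$, it outputs a solution with probability at least
$2^{-h(n)}$ on every solvable instance with $n$ vertices or variables. For
each input length it can be simulated by a polynomial-size circuit that takes
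the coins as extra inputs. This is all we use, so our results also hold for
non-uniform algorithms. In \col\ the input is a graph and an integer $k\le n$,
and a solution is a proper coloring with at most $k$ colors.

For $s\ge2$, an instance of $\CSP(s,d)$ has $s$ variables over a domain of
size $d$, and a set $C_{ab}$ of allowed value pairs for all $1\le a<b\le s$. A
solution is a tuple $(w_1,\dots,w_s)$ with $(w_a,w_b)\in C_{ab}$ for all
$a<b$. We encode an instance by $\binom s2d^2$ bits, one per pair. This is the
multicolored $s$-\textsc{Clique} problem with parts of size $d$. A refuter for
$\CSP(s,d)$ also serves for all smaller domains, as we can forbid every pair
that involves a surplus value.

We need two simple reductions. The first is the standard grouping of clauses.

\begin{lemma}\label{lem:group}
Let $2\le s\le D$ and $N\le s\lfloor D/3\rfloor$. If $\CSP(s,2^D)$ has a
refuter of size $\sigma$, then \tsat\ with $N$ clauses has a refuter of size
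$\sigma+2^{O(D)}$.
\end{lemma}

\begin{proof}
Split the clauses into $s$ groups of at most $\lfloor D/3\rfloor$ clauses. A
value in $\{0,1\}^D$ for a group specifies a truth value for each of its
literal occurrences. Allow a pair of values for two groups if together they
describe a consistent assignment that satisfies both groups. The resulting
instance has a solution exactly when the formula is satisfiable, and a circuit
of size $2^{O(D)}$ computes it.
\end{proof}

\begin{lemma}\label{lem:or}
From $R$ instances $x_1,\dots,x_R$ of $\CSP(s,d)$ we can compute in polynomial
time an instance of $\CSP(s,Rd)$ whose solutions are exactly the tuples
$((j,w_1),\dots,(j,w_s))$ such that $(w_1,\dots,w_s)$ is a solution of $x_j$.
\end{lemma}

\begin{proof}
The values are the pairs $(j,w)$. For variables $a<b$, allow $(j,w)$ together
with $(j',w')$ if $j=j'$ and $x_j$ allows $(w,w')$ for $a,b$.
\end{proof}

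We call this instance the \emph{union} of $x_1,\dots,x_R$.

\section{From Selectors to Refuters}\label{sec:sel}

Fix a set $L\subseteq\{0,1\}^\ell$. A \emph{table} is a $t\times R$ array $X$
of strings of length $\ell$. It is \emph{feasible} if every row contains a
member of $L$.

\begin{definition}
A \emph{$(t,R,B)$-selector} for $L$ is a circuit $S$ that takes a table $X$
and coins $r\in\{0,1\}^\rho$, outputs either $\bot$ or a vector $J\in[R]^t$,
and has the following properties.
\begin{enumerate}
\item Whenever $S(X,r)=J$, we have $X_{i,J_i}\in L$ for all $i\in[t]$.
\item If $X$ is feasible, then $\Pr_r[S(X,r)\neq\bot]\ge2^{-B}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:sel}
Let $R\ge2$ and $B\le t(\log R-1)$. If $L$ has a $(t,R,B)$-selector of size
$\sigma$, then $L$ has a refuter of size $\sigma^{O(1)}$, where the exponent
is an absolute constant.
\end{theorem}

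Here is the idea. Start with a table full of yes-instances and replace them by
no-instances, one at a time. When a row has $p$ yes-instances left, one of
them is selected in at least a $1/p$ fraction of the successful runs. If the
selector simply lost those runs each time we replaced such an entry, it would
lose $\sum_{p=2}^R\log\frac p{p-1}=\log R$ bits per row, which is more than it
is allowed. So at some point it must compensate, and it must do so for
\emph{every} no-instance that we could insert. At that point, no-instances are
distinguished from typical yes-instances by having \emph{more} successful runs
that avoid the cell in question. A nondeterministic circuit can certify that
there are many such runs.

We first fix notation. We may assume that $L$ and its complement are nonempty.
For a table $X$ and a cell $c=(i,j)$, let
\[
G(X)=\{r: S(X,r)\ne\bot\},\qquad
G_c(X)=\{r\in G(X): S(X,r)_i\neq j\},
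\]
and write $g(X)$ and $g_c(X)$ for the sizes of these sets. By adding
$\lceil\log 6R\rceil$ unused coins, and counting them in $\rho$, we may assume
that $g(X)\ge6R$ for every feasible $X$. The definition of a selector gives
three facts.
\begin{enumerate}
\item[(F1)] If $X$ is feasible, then $\rho-B\le\log g(X)\le\rho$.
\item[(F2)] If $X_c\notin L$, then $g_c(X)=g(X)$.
\item[(F3)] If $P$ is the set of cells of some row that contain members of
$L$, then $\sum_{c\in P}g_c(X)=(|P|-1)\,g(X)$.
\end{enumerate}
For (F3), note that every successful run selects exactly one cell of $P$.

\begin{proof}[Proof of Theorem~\ref{thm:sel}]
Lemma~\ref{lem:test} below provides, for every nonempty $Y\subseteq L$, a
nondeterministic circuit of size $\sigma^{O(1)}$ that accepts all strings
outside $L$ and rejects at least a $1/(4R\rho)$ fraction of $Y$. Start with
$Y=L$, apply the lemma, remove the rejected strings from $Y$, and repeat.
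After $4R\rho\ell$ rounds at most $2^\ell e^{-\ell}<1$ strings remain. The
conjunction of the circuits, with separate auxiliary inputs, is a refuter.
\end{proof}

\subsection{Finding a Cell That Reveals No-Instances}

Fix a nonempty $Y\subseteq L$ and put $\eta=1/(2R)$. A \emph{template} $Z$ is
a table in which some cells hold strings outside $L$ and the others are
\emph{free}, with at least one free cell in each row. We write $X\sim Z$ for
the random table obtained by filling the free cells with independent uniform
elements of $Y$. This table is always feasible. We write $X[c\gets x]$ and
$Z[c\gets x]$ for the result of putting $x$ in cell $c$.

For a template $Z$, a free cell $c$, and a string $x\in\{0,1\}^\ell$, define
\[
\Phi(Z)=\E_{X\sim Z}\log g(X),\qquad
\score_{Z,c}(x)=\E_{X\sim Z}\log\bigl(1+g_c(X[c\gets x])\bigr).
\]
By (F1) we have $\rho-B\le\Phi(Z)\le\rho$. Scores lie in $[0,\rho+1]$.

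\begin{lemma}\label{lem:gap}
There are a template $Z$, a free cell $c$, and a number $\theta\le\rho$ such
that
\[
\score_{Z,c}(x)\ge\theta\ \text{ for all }x\notin L,
\qquad\text{and}\qquad
\E_{y\in Y}\,\score_{Z,c}(y)\le\theta-\eta .
\]
\end{lemma}

\begin{proof}
Let $T=t(R-1)$. We build templates $Z_0,\dots,Z_T$, starting with all cells
free and filling one cell per step.

Given $Z_a$ with $a<T$, take a row whose set $P$ of free cells has size
$p\ge2$, and put $\lambda_a=\log\frac p{p-1}$. For every outcome $X\sim Z_a$,
concavity and (F3) give
\begin{align*}
\frac1p\sum_{c\in P}\log(1+g_c(X))
&\le\log\Bigl(1+\frac{p-1}p\,g(X)\Bigr)\\
&\le\log g(X)-\lambda_a+\log\Bigl(1+\frac2{g(X)}\Bigr)
\ \le\ \log g(X)-\lambda_a+\eta .
\end{align*}
The last step uses $\log(1+2/g)\le3/g$ and $g\ge6R$. Taking expectations, we
find a cell $c\in P$ with
\begin{equation}\label{eq:yes}
\E_{y\in Y}\,\score_{Z_a,c}(y)=\E_{X\sim Z_a}\log(1+g_c(X))
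\le\Phi(Z_a)-\lambda_a+\eta .
\end{equation}
The equality holds because cell $c$ of $X$ is uniform in $Y$ and independent
of the other cells.

Now choose $x^*\notin L$ to minimize $\Phi(Z_a[c\gets x^*])$, and set
$Z_{a+1}=Z_a[c\gets x^*]$. This is a template because $p\ge2$. By (F2), every
$x\notin L$ satisfies
\begin{equation}\label{eq:no}
\score_{Z_a,c}(x)\ge\Phi(Z_a[c\gets x])\ge\Phi(Z_{a+1}).
\end{equation}

If $\Phi(Z_{a+1})\ge\Phi(Z_a)-\lambda_a+2\eta$ for some $a$, then
\eqref{eq:yes} and \eqref{eq:no} prove the lemma with $Z=Z_a$ and
$\theta=\Phi(Z_{a+1})$. Suppose that this never happens. In each row, $p$
takes every value from $R$ down to $2$ once, so $\sum_a\lambda_a=t\log R$.
Also $2\eta T<t$. Summing over all steps gives
\[
\Phi(Z_T)<\Phi(Z_0)-t\log R+2\eta T<\rho-t(\log R-1)\le\rho-B,
\]
which contradicts (F1).
\end{proof}

\subsection{Certifying a High Score}

\begin{lemma}\label{lem:test}
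For every nonempty $Y\subseteq L$ there is a nondeterministic circuit of size
$\sigma^{O(1)}$ that accepts every $x\notin L$ and rejects at least a
$1/(4R\rho)$ fraction of $Y$.
\end{lemma}

\begin{proof}
Take $Z,c,\theta$ from Lemma~\ref{lem:gap} and write $\score$ for
$\score_{Z,c}$. Let
\[
Y'=\{y\in Y:\score(y)\le\theta-\eta/2\},\qquad\alpha=|Y'|/|Y|.
\]
Scores are nonnegative, so $\theta\ge\eta$ and
$\theta-\eta\ge(1-\alpha)(\theta-\eta/2)$. Hence
$\alpha\ge\eta/(2\theta)\ge1/(4R\rho)$. We construct a circuit that rejects
all of $Y'$.

\emph{Sampling.} Let $M=128R^2(\rho+1)^2(\ell+2)$ and draw independent tables
$X^1,\dots,X^M\sim Z$. For $x\in\{0,1\}^\ell$ define the product set
\[
W(x)=\prod_{u=1}^M\Bigl(\{*\}\cup G_c(X^u[c\gets x])\Bigr).
\]
We encode $*$ as $0^{\rho+1}$ and a coin sequence $r$ as $1r$, so that
$W(x)\subseteq\F_2^{M(\rho+1)}$. The quantity $\log|W(x)|$ is a sum of $M$
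independent variables in $[0,\rho+1]$, each with mean $\score(x)$. By
Hoeffding's inequality, it differs from $M\cdot\score(x)$ by more than
$M\eta/8$ with probability at most
\[
2\exp\Bigl(-\frac{2M(\eta/8)^2}{(\rho+1)^2}\Bigr)=2e^{-(\ell+2)}<2^{-\ell}.
\]
We can therefore fix tables for which this happens for no $x$. Then
$\log|W(x)|\ge M(\theta-\eta/8)$ for $x\notin L$, and $\log|W(y)|\le
M(\theta-3\eta/8)$ for $y\in Y'$. The two bounds differ by
$M\eta/4\ge2\ell+5$. With $\kappa=\lceil M(\theta-3\eta/8)\rceil+\ell+2$ we
obtain
\[
|W(x)|\ge2^{\kappa+\ell+2}\ \ (x\notin L),\qquad
|W(y)|\le2^{\kappa-\ell-2}\ \ (y\in Y').
\]
In particular, $0<\kappa\le M(\rho+1)$.

\emph{Hashing.} Let $H\colon\F_2^{M(\rho+1)}\to\F_2^\kappa$ be a uniformly
random affine map. Its values are uniform and pairwise independent. For
$x\notin L$, Chebyshev's inequality gives $\Pr[0\notin
H(W(x))]\le2^\kappa/|W(x)|\le2^{-\ell-2}$. For $y\in Y'$, the union bound
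gives $\Pr[0\in H(W(y))]\le2^{-\ell-2}$. There are only $2^\ell$ strings, so
we can fix an $H$ for which none of these events occurs.

The circuit has $X^1,\dots,X^M$ and $H$ built in. On input $x$ it guesses $w$
and accepts if $w\in W(x)$ and $H(w)=0$. Membership in $W(x)$ is checked with
$M$ copies of $S$. Since $R$, $\ell$, and $\rho$ are $O(\sigma)$, the size is
$\sigma^{O(1)}$.
\end{proof}

\section{Graph Coloring}\label{sec:col}

We now prove our main result.

\begin{theorem}\label{thm:col}
Let $A$ be an OPP algorithm for \col.
\begin{enumerate}
\item Suppose that $A$ has success exponent $O(n(\log n)^{1-\gamma})$, where
$0<\gamma\le1$. Then \tsat\ with $N$ clauses has refuters of size
$2^{O(N^{1/(1+\gamma)})}$, so \rsh\ is false. In particular, success
probability $c^{-n}$ gives refuters of size $2^{O(\sqrt N)}$.
\item Suppose that $A$ has success exponent $o(n\log n)$ on instances with
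$k\le n^\delta$, where $0<\delta\le1$. Then \rcl\ is false.
\item Suppose that $A$ has success exponent $O(n)$ on instances with
$k\le2^{(\log n)^\beta}$, where $1/2<\beta\le1$. Then \tsat\ with $N$ clauses
has refuters of size $2^{O(N^{1/(2\beta)})}$, so \rsh\ is false.
\end{enumerate}
\end{theorem}

All three parts come from one calculation. We turn each row of a table of
$\CSP(s,d)$ instances into its union, and encode it at an amortized cost of
$s+1$ vertices. If $A$ loses $h/n$ bits per vertex, it loses roughly
$(s+1)h/n$ bits per row, while Theorem~\ref{thm:sel} tolerates $\Omega(\log
n)$. Thus the better $A$ is, the larger we can make $s$, and the harder the
problem for which we obtain refuters of size $n^{O(1)}$. The precise statement
is the following lemma, proved in Section~\ref{sec:colsel}.

\begin{lemma}\label{lem:master}
Let $s\ge2$ and $D,m\ge1$ be integers, and let $k=2^{4D}$ and $n=m(s+1)k$.
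Suppose that $A$ finds a $k$-coloring of every $k$-colorable $n$-vertex graph
with probability at least $2^{-h}$, where $h\ge0$ and
\begin{equation}\label{eq:cond}
(s+1)\Bigl(\frac hn+2\Bigr)\le D .
\end{equation}
Then $\CSP(s,2^D)$ has a refuter of size $n^{O(1)}$, where the exponent
depends only on $A$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:col}]
Throughout, $D$ is sufficiently large and $k=2^{4D}$.

For part 1, let $h\le cn(\log n)^{1-\gamma}$ with $c\ge1$. Take $m=1$ and
$s=\lfloor D^\gamma/(7c)\rfloor-1$. Then $\log n\le5D$, so
$h/n+2\le7cD^{1-\gamma}$ and \eqref{eq:cond} holds. Lemma~\ref{lem:master}
gives a refuter of size $2^{O(D)}$ for $\CSP(s,2^D)$. Since $s\lfloor
D/3\rfloor=\Omega(D^{1+\gamma})$, we can apply Lemma~\ref{lem:group} to
formulas with $N$ clauses using some $D=O(N^{1/(1+\gamma)})$.

For part 2, fix any $s\ge2$ and take $m=k^{\lceil1/\delta\rceil-1}$. Then
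$n=(s+1)k^{\lceil1/\delta\rceil}$, so $k\le n^\delta$ and $\log n=O(D)$. Hence
$h/n=o(D)$, and \eqref{eq:cond} holds for all large $D$. For $d=2^D$ we obtain
refuters for $\CSP(s,d)$ of size $n^{O(1)}=O_s(d^C)$, where $C$ depends only
on $A$ and $\delta$. Rounding up to a power of two extends this to all $d$.

For part 3, let $h\le cn$. Take $s=\lfloor D/(c+2)\rfloor-1$ and
$m=2^{\lceil(4D)^{1/\beta}\rceil}$. Then \eqref{eq:cond} holds, and $n\ge m$
implies $k\le2^{(\log n)^\beta}$. We obtain a refuter of size
$n^{O(1)}=2^{O(D^{1/\beta})}$. Since $s\lfloor D/3\rfloor=\Omega(D^2)$,
Lemma~\ref{lem:group} applies with $D=O(\sqrt N)$.
\end{proof}

\subsection{Packing Instances into an Affine Plane}

\begin{lemma}\label{lem:pack}
Let $q\ge s\ge2$, where $q$ is a power of two. There is a randomized
polynomial-time algorithm that takes $q^2$ instances of $\CSP(s,q)$ and
outputs a graph $G$ on $(s+1)q^2$ vertices with the following properties.
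\begin{enumerate}
\item For every outcome of the coins, any proper coloring of $G$ with $q^2$
colors can be turned in polynomial time into solutions of all the instances.
Moreover, all its color classes have size $s+1$.
\item If all the instances have solutions, then $G$ is $q^2$-colorable with
probability at least $e^{-sq^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify the domain with the field $\F_q$, and index the instances by the
points $p\in\F_q^2$. Let $C^p_{ab}$ be the sets of allowed pairs of instance
$p$. Fix distinct slopes $\mu_1,\dots,\mu_s\in\F_q$. A \emph{line of type $a$}
is a set $\{(u,\mu_au+v):u\in\F_q\}$ with $v\in\F_q$. There are $q$ lines of
each type, each with $q$ points. Every point $p$ lies on exactly one line
$\Lambda_a(p)$ of type $a$, and two lines of different types meet in exactly
one point.

Choose independent uniform shifts $\tau_{p,a}\in\F_q$, for all $p\in\F_q^2$
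and $a\in[s]$. The graph $G$ is defined as follows.
\begin{enumerate}
\item[(i)] There is a clique of $q^2$ vertices $z_p$, one for each point.
\item[(ii)] For each of the $sq$ lines $\Lambda$ there is a clique of $q$
vertices $(\Lambda,f)$, $f\in\F_q$, called the \emph{block} of $\Lambda$.
\item[(iii)] The vertex $(\Lambda,f)$ is adjacent to $z_p$ if and only if
$p\notin\Lambda$.
\item[(iv)] If $\Lambda,\Lambda'$ have types $a<b$ and meet in $p$, then
$(\Lambda,f)$ is adjacent to $(\Lambda',f')$ if and only if
$(f-\tau_{p,a},\,f'-\tau_{p,b})\notin C^p_{ab}$.
\end{enumerate}
There are no other edges. The number of vertices is $q^2+sq\cdot q$.

For the first property, take a proper coloring with $q^2$ colors. By (i) we
can name the colors so that $z_p$ has color $p$. By (iii), the block of
$\Lambda$ uses only colors $p\in\Lambda$. It is a clique on $q=|\Lambda|$
vertices, so it uses each of them exactly once. The class of color $p$
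therefore consists of $z_p$ and one vertex $(\Lambda_a(p),f_a)$ for each
$a\in[s]$. These vertices are pairwise non-adjacent, and the lines
$\Lambda_a(p)$ meet in $p$. By (iv), the tuple $(f_a-\tau_{p,a})_{a\in[s]}$ is
a solution of instance $p$.

For the second property, fix a solution $(w_{p,1},\dots,w_{p,s})$ of each
instance $p$, independently of the shifts. Call a line $\Lambda$ of type $a$
\emph{good} if the map $p\mapsto w_{p,a}+\tau_{p,a}$ is a bijection from
$\Lambda$ to $\F_q$. This has probability $q!/q^q\ge e^{-q}$. Different lines
depend on disjoint sets of shifts, so all $sq$ lines are good with probability
at least $e^{-sq^2}$.

In that case, give color $p$ to $z_p$ and to the vertices
$(\Lambda_a(p),w_{p,a}+\tau_{p,a})$, $a\in[s]$. Since all lines are good,
every vertex receives exactly one color. Each color class is independent, by
(iii) and (iv).
\end{proof}

\subsection{From Colorings to Selectors}\label{sec:colsel}

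\begin{proof}[Proof of Lemma~\ref{lem:master}]
Put $R=d=2^D$ and $q=Rd$, so that $k=q^2$. Let $t=mq^2$, so that $n=(s+1)t$.
By \eqref{eq:cond} we have $s\le D\le q$. Let $L$ be the set of instances of
$\CSP(s,d)$ that have a solution. We construct a selector for $L$.

Given a $t\times R$ table, replace each row by its union (Lemma~\ref{lem:or}).
This gives $t$ instances of $\CSP(s,q)$. Split them into $m$ batches of $q^2$
instances, and apply Lemma~\ref{lem:pack} to each batch with independent
coins. Run $A$ with $k$ colors on the disjoint union of the $m$ graphs, which
has $n$ vertices. If $A$ fails, output $\bot$. Otherwise, decode the coloring
into a solution for the union of each row $i$. This solution names an index
$J_i$ and contains a solution of the instance in cell $(i,J_i)$. Output
$(J_1,\dots,J_t)$.

Every selected entry is in $L$. If the table is feasible, then all the unions
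have solutions, and the graph is $k$-colorable with probability at least
$e^{-st}$. In that case $A$ succeeds with probability at least $2^{-h}$. We
thus have a $(t,R,B)$-selector of size $n^{O(1)}$ with $B=h+st\log e$. By
\eqref{eq:cond},
\[
\frac Bt=(s+1)\frac hn+s\log e\le(s+1)\Bigl(\frac hn+2\Bigr)-1\le D-1=\log R-1 .
\]
Theorem~\ref{thm:sel} now gives the refuter.
\end{proof}

\section{CNF Formulas of Logarithmic Width}\label{sec:cnf}

For $0<\delta\le1$, call a CNF formula on $n$ variables
\emph{$\delta$-light} if it has at most $n^{1+\delta}$ clauses, each of width
at most $\delta\log n$.

\begin{theorem}\label{thm:cnf}
Let $A$ be an OPP algorithm for the satisfiability of $\delta$-light formulas.
\begin{enumerate}
\item If $A$ has success exponent $o(n)$, then \rcl\ is false.
\item If $A$ has success exponent $n/(\log n)^\gamma$, where $0<\gamma\le1$,
then \tsat\ with $N$ clauses has refuters of size $2^{O(N^{1/(1+\gamma)})}$,
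so \rsh\ is false.
\end{enumerate}
\end{theorem}

No packing is needed here, because clauses do not count towards $n$. Each row
receives its own variables. A Boolean variable carries one bit where a vertex
carried $\Theta(\log n)$ bits, and the bounds are smaller by that factor.

\begin{proof}
Let $D$ be large and $2\le s\le D$. Put $R=d=2^D$, $t=2^{\lceil5D/\delta\rceil}$,
and $n=2Dst$. Given a $t\times R$ table of $\CSP(s,d)$ instances, form the
union of each row. Represent each of its $s$ variables by $2D$ new Boolean
variables, and exclude each forbidden pair of values by one clause of width
$4D$. The conjunction over all rows has $n$ variables and at most
$ts^22^{4D}\le n2^{5D}\le n^{1+\delta}$ clauses. As $4D\le\delta\log n$, it is
$\delta$-light.

The formula is satisfiable exactly when the table is feasible, and a
satisfying assignment names a solvable entry in each row. If $A$ has success
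exponent $h$, we obtain a $(t,R,h)$-selector of size $n^{O(1)}$. Suppose that
$h\le n/(4s)$. Then $h\le Dt/2\le t(\log R-1)$, and Theorem~\ref{thm:sel}
gives a refuter for $\CSP(s,d)$ of size $n^{O(1)}\le d^C$, where $C$ depends
only on $A$ and $\delta$.

In part 1, the condition $h\le n/(4s)$ holds for every fixed $s$ once $D$ is
large, so \rcl\ is false. In part 2 it holds for $s=\lfloor D^\gamma/4\rfloor$,
because $\log n\ge D$. We then apply Lemma~\ref{lem:group} with
$D=O(N^{1/(1+\gamma)})$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Witness Compression}

A \emph{$b$-bit witness compression} is a randomized polynomial-time algorithm
that maps an instance to a circuit with $b$ inputs. If the instance is
solvable, then with probability at least $1/2$ some input must make the
circuit output a solution. Listing the colors gives \col\ a compression to
$n\lceil\log n\rceil$ bits.

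\begin{corollary}
Under \rcl, \col\ has no witness compression to $o(n\log n)$ bits. Under \rsh,
it has none to $O(n(\log n)^{1-\gamma})$ bits, for any $\gamma>0$.
\end{corollary}

\begin{proof}
Evaluate the circuit on a random input and check the result. This is an OPP
algorithm with success exponent $b+1$, so Theorem~\ref{thm:col} applies.
\end{proof}

\subsection{Other Graph Problems}

In \textsc{Clique Factor} we are given a graph and an integer $r$, and must
partition the vertices into cliques of size exactly $r$.

\begin{corollary}
Under \rcl, none of the following problems has an OPP algorithm with success
exponent $o(n\log n)$ on graphs with at most $n$ vertices: \textsc{Partition
into Cliques}, \textsc{List Coloring}, \textsc{Graph Homomorphism},
\textsc{Clique Factor}, and \textsc{Subgraph Isomorphism}. Under \rsh, none
has success exponent $O(n(\log n)^{1-\gamma})$, for any $\gamma>0$.
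\end{corollary}

\begin{proof}
The first three problems contain \col, by taking the complement graph, full
lists, and the target $K_k$, respectively. For the last two, consider part 1
of Theorem~\ref{thm:col}, and part 2 with $\delta=1$. Both proofs take $m=1$,
so they run $A$ only on graphs $G$ from Lemma~\ref{lem:pack}. By that lemma,
the $q^2$-colorings of $G$ are exactly the partitions of the complement of $G$
into cliques of size $s+1$. Such a partition is also an embedding of $q^2$
disjoint copies of $K_{s+1}$ into the complement of $G$.
\end{proof}

\appendix

\section{Complexity Hypotheses}\label{sec:hyp}

\subsection{List of Hypotheses}

\begin{enumerate}
\item \rsh: There is no $\alpha<1$ such that \tsat\ on formulas with $N$
clauses has refuters of size $2^{O(N^\alpha)}$.
\item \rcl: For every $C$ there is an $s$ such that $\CSP(s,d)$ does not have
refuters of size $O(d^C)$ as $d\to\infty$.
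\item LWH \cite{Agg}: There is a $c>0$ such that no OPP algorithm for \tsat\
on $n$ variables has success exponent $cn$. (As reported in \cite{Agg}, this
was proposed concurrently by Kamath, Kumar, and Manurangsi.)
\end{enumerate}
We use only the first two as assumptions. Nondeterministic and non-uniform
forms of fine-grained hypotheses were studied by Carmosino et al.\
\cite{CGIMPS}, and refutations of fixed-parameter size by Dantchev, Martin,
and Szeider \cite{DMS}.

\subsection{Relations between the Hypotheses}

An algorithm gives a refuter of polynomially related size. Hence \rsh\ implies
the Satisfiability Hypothesis, and \rcl\ implies
$\mathrm{FPT}\ne\mathrm{W[1]}$. If $\mathrm{NP}\subseteq\mathrm{coNP/poly}$,
then \tsat\ and $\CSP(s,d)$ have refuters of size $N^{O(1)}$ and
$(sd)^{O(1)}$, respectively, so each hypothesis implies \nocollapse. The new
algorithms for \tsat\ have exponent $N^{1-o(1)}$ \cite{Gaspers} and do not
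contradict \rsh.

Finally, we justify our remark about a constant number of colors.

\begin{observation}\label{obs:lwh}
If the LWH is false, then for every fixed $k\ge3$ there is an OPP algorithm
that finds $k$-colorings with success exponent $n$.
\end{observation}

\begin{proof}
Use one variable for each vertex and color. For each edge and color, add a
clause saying that the endpoints do not both take that color. For each vertex,
add a clause saying that it takes some color, and split this clause into
clauses of width three with $k-3$ new variables. The formula has at most $2kn$
variables, and its satisfying assignments yield proper colorings. Apply an OPP
algorithm for \tsat\ with $c=1/(2k)$.
\end{proof}

\end{document}
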